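# Accelerated proximal quasi-Newton steps with the optimal rate in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ghanbari and Scheinberg proved an $O(1/k^2)$ rate for an accelerated proximal quasi-Newton method under a restrictive monotonicity condition on the Hessian estimates. We keep their proximal step and change the extrapolation. For arbitrary estimates $0\prec H_k\preceq MI$ on $\mathbb R^n$ we obtain the rate $O(MR^2\min\{k,n\}^{-2}e^{-ck/n})$, where $R$ is the initial distance to the solution set and $c>0$ is an absolute constant. Neither strong convexity nor a Lipschitz Hessian is assumed. The method is deterministic and uses $O(n^2)$ amortized additional operations per iteration. We prove a matching lower bound.

## 1. Introduction

We minimize $F=f+g$ on $\mathbb R^n$, where $f$ is convex with $L$-Lipschitz gradient and $g$ is proper, closed and convex. We assume that the set $X_*$ of minimizers is nonempty. Write $F_*=\min F$, fix $x_0\in\operatorname{dom}g$, and let $R=\operatorname{dist}(x_0,X_*)$. For $H\succ0$ put $\|v\|_H^2=v^THv$ and
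$$Q_H(u,y)=f(y)+\langle\nabla f(y),u-y\rangle+\tfrac12\|u-y\|_H^2+g(u).$$
As in [1], a *proximal quasi-Newton step* at $y$ produces a matrix $H$ and a point $p$ with
$$0\prec H\preceq MI,\qquad p=\arg\min_u Q_H(u,y),\qquad F(p)\le Q_H(p,y).\tag{1}$$
The rule for choosing $H$ is arbitrary; L-BFGS with backtracking is one example. The choice $H=LI$ is always admissible, with $M=L$.

### Previous results

Ghanbari and Scheinberg [1] prove two main results.

- If $f$ is $\gamma$-strongly convex, their unaccelerated method converges linearly with ratio $1-\eta\gamma/(\gamma+M)$, where $\eta\le1$.
- Their accelerated method has rate $O(1/k^2)$ if $\sigma_{k+1}H_{k+1}\preceq\sigma_kH_k$ for scalars $\sigma_k$ bounded away from zero.

They show that the last condition can fail for bounded $H_k$, and they leave better acceleration schemes as an open direction. Lee and Wright [2] extended the linear rate to a weaker convexity condition and to relative inexactness.

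The strongest global bounds I know of for convex problems are listed below. Here $T=\sqrt{LR^2/\varepsilon}$, and the middle three rows suppress problem constants.

| Method | Guarantee | Extra assumptions |
|---|---|---|
| Accelerated gradient [3, 4] | $O(T)$ gradients | none |
| Jiang–Mokhtari [5] | error $O(\min\{k^{-2},\sqrt{n\log k}\,k^{-5/2}\})$ | $g=0$, Lipschitz Hessian |
| Mokhtari–Patitucci [6] | error $O(\min\{k^{-2},nk^{-3}\})$ | $g=0$, Lipschitz Hessian |
| Lazy Hessians (see [6, §1.1]; improves [7]) | $\tilde O(n+n^{1/7}\varepsilon^{-2/7})$ equivalent gradients | $g=0$, Lipschitz Hessian |
| Cutting planes [8–11] | $O(n\log T)$ or $O(n\log(nT))$ oracle calls | a known bound on $R$ |

Among cutting-plane methods with this many calls, Vaidya's deterministic method [9] spends matrix-multiplication time per call. Jiang, Lee, Song and Wong [11] reach $O(n^2)$ operations per call, using randomization and fast rectangular matrix multiplication.

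### New results

Operation counts refer to exact real arithmetic with square roots.

**Theorem 1.** The algorithm of Section 4 makes at most one step (1) per iteration. For every admissible choice of the matrices and every $k\ge1$,
$$F(x_k)-F_*\le\frac{32MR^2}{\min\{k,n\}^2}\;2^{-k/(10240\,n)}.$$
Apart from the steps (1), it is deterministic, stores $O(n^2)$ numbers, and uses $O(kn^2)$ operations in its first $k$ iterations. It does not need to know $M$, $R$ or the target accuracy.

**Theorem 2.** Let $g=0$, $n\ge1$, $k\ge0$ and $L,R>0$. For every deterministic method making $k$ queries to $(f,\nabla f)$, there is a convex $f$ with $L$-Lipschitz gradient and a minimizer within distance $R$ of $x_0$ on which the output has error at least
$$\frac{LR^2}{1024\min\{k+1,n\}^2}\;4096^{-\lfloor k/n\rfloor}.$$

Take $H=LI$ and solve both bounds for $k$. For all $n$ and all $T\ge64$, the deterministic oracle complexity of smooth convex minimization is therefore
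$$\Theta\big(n\log(1+T/n)\big).$$

**Theorem 3.** Suppose $F(x)-F_*\ge\frac\gamma2\operatorname{dist}(x,X_*)^2$ for all $x$, as holds when $f$ is $\gamma$-strongly convex. Let $\kappa=\max\{1,M/\gamma\}$ and $0<\varepsilon\le1/2$. Without knowing $\gamma$ or $M$, one can reduce the initial gap by the factor $\varepsilon$ with
$$O\Big(\min\Big\{\sqrt\kappa\,\log\tfrac1\varepsilon,\ \ n\log\big(1+\tfrac1n\sqrt{\kappa/\varepsilon}\big)\Big\}\Big)$$
steps (1).

The corresponding bound in [1] is $O(\kappa\log(1/\varepsilon))$. Our main tool also gives a new cutting-plane method.

**Theorem 4.** Let a convex set $K\subseteq[-D,D]^n$ contain a ball of radius $\varepsilon$. A point of $K$ can be found deterministically with $O(n\log(2D/\varepsilon))$ separation queries and $O(n^3\log(2D/\varepsilon))$ further operations, without fast matrix multiplication.

**Comparison.** Theorem 1 removes the monotonicity condition of [1]. It replaces the polynomial rates of [5–7] by an exponential rate, under weaker assumptions and for composite objectives.

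It also improves on the better of accelerated gradient and cutting planes. At $T=n\log n$, both give $O(n\log n)$ calls, while we give $O(n\log\log n)$. For $T\ge n^{1+\Omega(1)}$ our oracle count has the same order as that of cutting planes. There the gain is reaching $O(n^2)$ work per call deterministically, with elementary linear algebra.

**Scope.** The exponential factor comes from a second variable metric that drives the extrapolation. We make no claim about the unmodified algorithm of [1]. Our results do not subsume bounds that use more structure, such as the sparse-Hessian and strongly convex superlinear bounds of [6]. The constants are large and have not been optimized.

## 2. The basic step and the first phase

Given a step (1), put $G=H(y-p)$, so that $G\in\nabla f(y)+\partial g(p)$. If $G=0$, the next inequality shows that $p$ is optimal, and we stop there. Convexity of $f$ and $g$ gives, for every $u$,
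$$
\begin{aligned}
F(u)&\ge f(y)+\langle\nabla f(y),p-y\rangle+g(p)+\langle G,u-p\rangle\\
&\ge F(p)-\tfrac12\|y-p\|_H^2+\langle G,u-p\rangle\\
&=F(p)+\langle G,u-y\rangle+\tfrac12\|G\|_{H^{-1}}^2 .
\end{aligned}\tag{2}
$$
The last term equals $\|G\|^2/(2\widehat M)$, where $\widehat M=\|G\|^2/\langle G,y-p\rangle\le M$ is computable.

**Step$(x,z,\theta)$**, for $x\in\operatorname{dom}g$ and $\theta\in(0,1]$. Perform (1) at $y=(1-\theta)x+\theta z$. Let $x^+$ be the better of $x$ and $p$, and put $\delta=F(x)-F(x^+)\ge0$. Return $x^+,G,\widehat M,\delta$.

Add $1-\theta$ times (2) at $x$ to $\theta$ times (2) at $u$, and use $F(p)\ge F(x)-\delta$. This gives
$$\theta\langle G,z-u\rangle\ \ge\ \theta\big(F(x)-F(u)\big)-\delta+\frac{\|G\|^2}{2\widehat M}.\tag{3}$$

*Inexact steps.* The analysis uses only (3) and $\delta\ge0$. Suppose $p$ is an approximate minimizer with $F(p)\le Q_H(p,y)$. Suppose also that we know $G\in\nabla f(y)+\partial g(p)$ whose residual $e=G-H(y-p)$ satisfies $\|e\|_{H^{-1}}\le\sigma\|G\|_{H^{-1}}$, with $\sigma<1$. The last term of (2) then becomes $\frac12(\|G\|_{H^{-1}}^2-\|e\|_{H^{-1}}^2)$. Defining $\widehat M$ from this term, all the upper bounds hold with $M/(1-\sigma^2)$ in place of $M$.

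The first phase is a standard accelerated scheme [3, 4], in the linear-coupling form of [12].

**Phase I.** Set $z_0=x_0$. For $k=0,1,\dots$, let $\theta_k=2/(k+2)$ and obtain $x_{k+1},G_k,\widehat M_k$ from Step$(x_k,z_k,\theta_k)$. Then set
$$M_k=\max_{i\le k}\widehat M_i,\qquad z_{k+1}=z_k-\frac{G_k}{\theta_kM_k}.$$

**Lemma 5.** If $k\ge1$ and $F(u)\le F(x_k)$, then
$$F(x_k)-F(u)\le\frac{2M}{(k+1)^2}\big(\|x_0-u\|^2-\|z_k-u\|^2\big).$$

*Proof.* For $i\le k$ let $D_i=F(x_i)-F(u)\ge0$. By (3),
$$D_{i+1}-(1-\theta_i)D_i\le\theta_i\langle G_i,z_i-u\rangle-\frac{\|G_i\|^2}{2M_i}=\frac{\theta_i^2M_i}{2}\big(\|z_i-u\|^2-\|z_{i+1}-u\|^2\big).$$
Divide by $\theta_i^2M_i$ and sum over $i<k$. The claim follows from $\theta_0=1$, $(1-\theta_i)/\theta_i^2\le1/\theta_{i-1}^2$ and $M_{i-1}\le M_i\le M$. ∎

## 3. Localization by rank-one updates

The rank-one update below has the form used in Shor's space dilation [13] and the Online Newton Step [14]. Discarding old cuts goes back to [9, 15].

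The new ingredient is to remove a cut's *curvature* once the iterate has moved away from it, while keeping its *linear term*. An exact identity then shows that few cuts are removed. The surviving cuts force the determinant to grow.

We first recall greedy row selection [16].

**Lemma 6.** Given $V\in\mathbb R^{m\times n}$ of rank $n$, with $m=O(n)$, one can find in $O(n^3)$ operations an $n\times n$ row submatrix $\widehat V$ with $\det(\widehat V)^2\ge\det(V^TV)/\binom mn$.

*Proof.* Suppose $t>n$ rows remain. The scores $v^T(V^TV)^{-1}v$ of the rows sum to $n$. Deleting a row of least score therefore multiplies $\det(V^TV)$ by at least $1-n/t$. The product of these factors over $t=n+1,\dots,m$ is $1/\binom mn$. After each deletion, the Sherman–Morrison formula updates the inverse and all scores in $O(n^2)$ operations. ∎

Fix
$$N=4096\,n,\qquad \beta=1/256.$$
A *frame* $(c,B)$ consists of a point $c$ and an invertible matrix $B$ with rows $b_1,\dots,b_n$. An epoch takes a frame, receives vectors $a_i$ (*cuts*) one at a time, and returns a new frame. The cuts may be chosen adaptively.

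**Epoch$(c,B)$.** Start with $z=c$, $S=\emptyset$ and $\ell_1=\dots=\ell_n=0$. At all times let
$$W=\frac43\sum_{j=1}^n4^{-\ell_j}b_jb_j^T+\sum_{h\in S}a_ha_h^T .$$
For $i=1,\dots,N$, perform the following round.

1. Put $o_i=z$. Receive $a_i$ with $\tau_i:=a_i^TW^{-1}a_i\le1/64$. Call the cut *full* if equality holds and *short* otherwise.
2. Set $z\leftarrow z-W^{-1}a_i/(1+\tau_i)$. Then add $i$ to $S$.
3. Remove from $S$ every $h$ with $|\langle a_h,z-o_h\rangle|\ge1/2$. Increase $\ell_j$ by one for every $j$ with $2^{-\ell_j}|\langle b_j,z-c\rangle|\ge4$.
4. If $\sum_j\ell_j>12n$, stop early and declare failure.

After $N$ rounds, let $V$ have the rows $2^{-\ell_j}b_j$ ($j\le n$) and $a_i$ ($i\in S$). Apply Lemma 6 and put $\widehat B=\widehat V/4096$. If $|\det\widehat B|\ge2^n|\det B|$, the epoch *succeeds* and returns $(z,\widehat B)$. Otherwise it *fails*. Every failed epoch returns $(c,B/2)$.

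**Cost.** The matrix $W$ undergoes at most $2N+13n$ rank-one changes, and each updates $W^{-1}$ in $O(n^2)$ operations. The tests cost $O(n^2)$ per round. So an epoch takes $O(n^3)$ operations and $O(n^2)$ memory.

For the analysis, fix $u\in\mathbb R^n$ and $\rho\ge0$, and assume that every cut received satisfies
$$m_i:=\langle a_i,o_i-u\rangle+\beta\ \ge\ \rho\|a_i\|.\tag{4}$$
Define the potential of a frame by
$$P=P(c,B)=\sum_{j=1}^n\big(|\langle b_j,u-c\rangle|+\rho\|b_j\|\big).$$
Hadamard's inequality and the AM–GM inequality give
$$P\ge\rho\,n\,|\det B|^{1/n}.\tag{5}$$

**Lemma 7.** After step 3 of any round, if $q$ cuts have been removed so far, then
$$\frac38\sum_i m_i+\frac q8+8\sum_j\ell_j\le9P+64n.\tag{6}$$
The first sum runs over all cuts received so far.

*Proof.* We use two families of affine functions, called *terms*:

- the *base terms* $\psi_{j,l}(v)=2^{-l}\langle b_j,v-c\rangle$, for $j\le n$ and integers $l\ge0$;
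- the *cut terms* $\psi_i(v)=1+\langle a_i,v-o_i\rangle$, one for each cut received.

A base term is *live* if $l\ge\ell_j$, and a cut term is live if $i\in S$. Since $\sum_{l\ge\ell}4^{-l}=\frac43 4^{-\ell}$, the matrix $W$ is the sum of $\nabla\psi\,\nabla\psi^T$ over the live terms.

Give each term $\psi$ a weight $w_\psi$. While the term is live, $w_\psi=\psi(z)$. When it ceases to be live, its weight is frozen at its current value. All series below converge geometrically.

*Bounds on the weights.* The displacement $d=-W^{-1}a_i/(1+\tau_i)$ in step 2 has $\|d\|_W\le1/8$. A live term has $\nabla\psi\,\nabla\psi^T\preceq W$, so its weight changes by at most $1/8$. The new cut term gets weight $1/(1+\tau_i)$. By induction, after step 3:

- live base terms have $|w|<4$, and frozen ones have $4\le|w|\le33/8$;
- live cut terms have $|w-1|<1/2$, and frozen ones have $1/2\le|w-1|\le5/8$.

One increment of $\ell_j$ per round suffices here, because $33/16<4$.

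*An identity.* We claim that the affine function
$$\Lambda(v)=\sum_\psi\big(w_\psi\,\psi(v)-\tfrac12w_\psi^2\big)$$
is the constant $\sum_i\frac1{2(1+\tau_i)}$. Initially all weights vanish, and step 3 changes no weight. Step 2 changes the gradient of $\Lambda$ by $Wd+a_i/(1+\tau_i)=0$, where $W$ is the matrix before the step.

To find the change in value, evaluate at $v=o_i$. Each previously live term has $\psi(o_i)$ equal to its old weight, so its summand changes by $-\frac12\langle\nabla\psi,d\rangle^2$. Including the new term, the total change is
$$-\frac{\tau_i}{2(1+\tau_i)^2}+\frac1{1+\tau_i}-\frac1{2(1+\tau_i)^2}=\frac1{2(1+\tau_i)}.$$
This proves the claim. Evaluating at $v=u$ and rearranging gives
$$\sum_iw_i\langle a_i,o_i-u\rangle+\frac12\sum_i(1-w_i)^2+\frac12\sum_{j,l}w_{j,l}^2=\sum_{j,l}w_{j,l}\psi_{j,l}(u)+\sum_i\frac{\tau_i}{2(1+\tau_i)}.$$

The right side is at most $\frac{33}{8}\cdot2P+N/128\le9P+32n$. On the left, $m_i\ge0$ and $3/8\le w_i\le2$, so the first sum is at least $\frac38\sum m_i-2\beta N=\frac38\sum m_i-32n$. The second term is at least $q/8$. There are $\sum_j\ell_j$ frozen base terms, so the third is at least $8\sum_j\ell_j$. ∎

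**Proposition 8.** Assume (4).

(a) The returned frame has potential $P^+\le P/2+n$.

(b) If $P\le3n$, the epoch does not stop early and $\sum_im_i\le256n$. If in addition at most $256n$ cuts are short, the epoch succeeds.

*Proof.* (a) After a failure, $P^+=P/2$. After a success,
$$4096\,P^+\le\sum_{v\text{ row of }V}\big(|\langle v,u-z\rangle|+\rho\|v\|\big).$$
The rows $2^{-\ell_j}b_j$ contribute at most $P+4n$. A row $a_i$ contributes at most $2m_i+\beta+\frac12$, by (4) and $|\langle a_i,z-o_i\rangle|<\frac12$. By (6), $\sum m_i\le24P+171n$. Hence
$$4096\,P^+\le P+4n+2(24P+171n)+16n+2048n=49P+2410n,$$
which implies (a).

(b) The right side of (6) is at most $96n$. So throughout the epoch,
$$\sum_j\ell_j\le12n,\qquad q\le768n,\qquad\sum_im_i\le256n.$$
Suppose at most $256n$ cuts are short. Then the final set $S$ contains at least $3072n$ full cuts.

Build $V^TV$ from $\sum_j4^{-\ell_j}b_jb_j^T$, with the final $\ell_j$, by adding $a_ia_i^T$ for $i\in S$ in increasing order. Let $U$ be the partial sum just before $i$ is added. The $\ell_j$ never decrease and removed cuts never return, so $U\preceq W$ for the matrix $W$ at the start of round $i$. Adding $a_ia_i^T$ therefore multiplies the determinant by $1+a_i^TU^{-1}a_i\ge1+\tau_i$. Using $\ln(65/64)\ge1/65$, we get
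$$\det(V^TV)\ge4^{-12n}(65/64)^{3072n}\det(B)^2\ge e^{30n}\det(B)^2.$$
Finally, $\binom{N+n}n\le(4097e)^n$ and $4096^2\cdot4097e<e^{26}$. Lemma 6 gives $\det(\widehat B)^2\ge e^{4n}\det(B)^2\ge4^n\det(B)^2$, so the epoch succeeds. ∎

**Proof of Theorem 4.** Run epochs starting from the frame $(0,I/D)$, querying the oracle at each $o_i$. Unless $o_i\in K$, it returns $v\ne0$ with $\langle v,o_i-x\rangle\ge0$ for all $x\in K$. Supply the full cut $a_i=v/(8\|v\|_{W^{-1}})$.

Then (4) holds with $u$ the centre of the ball and $\rho=\varepsilon\le D$. Initially $P\le2n$. By Proposition 8, this bound persists and every completed epoch succeeds. After $E$ completed epochs, (5) gives $\varepsilon n2^E/D\le2n$. Thus $E\le\log_2(2D/\varepsilon)$. ∎

## 4. The algorithm and the proof of Theorem 1

**Algorithm.** Run Phase I for $n$ iterations and put $r=\|z_n-x_0\|$. If $r=0$, stop, since $x_n$ is then optimal by Lemma 5.

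Otherwise run epochs one after another, starting from the frame $(x_0,(\sqrt n/r)I)$. Each round is one iteration. In step 1 of round $i$, call Step$(x,z,1/n)$ with the current iterate $x$ and the epoch's point $z$. Supply the cut
$$a_i=t_iG,\qquad t_i=\min\Big\{\frac1{8\|G\|_{W^{-1}}},\ \frac{\beta}{n\delta}\Big\},$$
where $\beta/0=\infty$. Then replace $x$ by $x^+$.

An epoch that stops early still counts as $N$ iterations, the remaining ones being idle. The cost claims of Theorem 1 follow from the cost of an epoch.

For $k<n$, the rate follows from Lemma 5. So fix $k\ge n$, and assume $\Delta:=F(x_k)-F_*>0$. Let $u\in X_*$ satisfy $\|u-x_0\|=R$, and put
$$\rho=\sqrt{2n\Delta/M},\qquad E=\lfloor(k-n)/N\rfloor.$$
We analyse the first $E$ epochs.

**The cuts satisfy (4).** Let $\Gamma_i\ge\Delta$ be the gap $F(x)-F_*$ before round $i$ of one of these epochs, and let $\delta_i$ be the decrease in that round. Apply (3) with $\theta=1/n$ and use $t_in\delta_i\le\beta$:
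$$m_i\ge t_i\Big(\Gamma_i+\frac{n\|G\|^2}{2M}\Big)\ge t_i\|G\|\sqrt{\frac{2n\Gamma_i}M}\ge\rho\|a_i\|.\tag{7}$$

**A failed epoch with $P\le3n$ at least halves the gap.** By Proposition 8(b), its set $I$ of short cuts has $|I|>256n$. For $i\in I$ we have $t_i=\beta/(n\delta_i)$, so (7) gives $\Gamma_i/\delta_i\le256\,n\,m_i$. Hence $\sum_{i\in I}\Gamma_i/\delta_i\le(256n)^2$. By Cauchy–Schwarz,
$$\sum_{i\in I}\frac{\delta_i}{\Gamma_i}\ge\frac{|I|^2}{(256n)^2}>1.$$
The epoch multiplies the gap by $\prod_i(1-\delta_i/\Gamma_i)\le e^{-1}$.

**The initial frame.** Lemma 5 gives $\|z_n-u\|\le R$. Consequently $r\le2R$ and $R^2-\|z_n-u\|^2\le2Rr$. Using Lemma 5 again,
$$\Delta\le F(x_n)-F_*\le\frac{2M}{n^2}\min\{R^2,\,2Rr\}.\tag{8}$$
In particular $\rho\sqrt n\le2R$.

Let $(c_e,B_e)$ be the frame after $e$ epochs and $P_e$ its potential. Put $\lambda=\log_2(3R/r)>0$. Then
$$P_0\le\frac{\sqrt n}{r}\big(\sqrt nR+n\rho\big)\le2^\lambda n.$$
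Proposition 8(a) gives $P_e\le2n+2^{\lambda-e}n$. So $P_e\le3n$ whenever $e\ge\lambda$.

**Counting epochs.** Write $A=MR^2/n^2$, and let $\Phi$ be the number of failures among the $E$ epochs. At most $\lambda+1$ epochs start from a frame with index $e<\lambda$. Every other failure at least halves the gap. By (8),
$$\Delta\le\frac{4MRr}{n^2}\,2^{\lambda+1-\Phi}=24A\,2^{-\Phi}.\tag{9}$$

If $E<\lambda$, then (8) directly gives $\Delta\le12A\,2^{-\lambda}\le12A\,2^{-E}$.

Suppose instead that $E\ge\lambda$. Each success at least doubles $|\det B|^{1/n}$, and each failure halves it. By (5),
$$3n\ge P_E\ge\rho\,n\,2^{E-2\Phi}\sqrt n/r.$$
Squaring and using $r\le2R$, we obtain
$$\Delta\le18A\,4^{2\Phi-E}.\tag{10}$$
Use (9) when $\Phi\ge2E/5$, and (10) otherwise.

In all cases $\Delta\le24A\,2^{-2E/5}$. Since $E\ge k/N-4097/4096$ and $24\cdot2^{(2/5)(4097/4096)}<32$, we conclude that
$$\Delta\le32A\,2^{-k/(10240n)}.\qquad\blacksquare$$

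## 5. Proof of Theorem 3

Let $\Delta_0=F(x_0)-F_*$. The growth condition gives $MR^2\le2\kappa\Delta_0$, so Theorem 1 yields the second term of the minimum.

For the first term we use adaptive restarts based on function values, a known device (see, e.g., [17]). Run Phase I in blocks of $K$ iterations, each restarted from the previous output, beginning with $K=1$. Whenever two consecutive blocks of the same length decrease $F$ by $d$ and $d'$ with $d'>d/2$, double $K$.

Consider a block starting at $x$ with gap $\Gamma$, and let $\bar x$ be the projection of $x$ onto $X_*$. For $t\in[0,1]$, apply Lemma 5 with $u=(1-t)x+t\bar x$. The gap $\Gamma'$ after the block satisfies
$$\Gamma'\le(1-t)\Gamma+\frac{4\kappa t^2}{K^2}\,\Gamma.$$
If the hypothesis of Lemma 5 fails, the output is better than $u$, and this inequality holds trivially.

If $K^2\ge16\kappa$, take $t=1$ to get $\Gamma'\le\Gamma/4$. Then $d'\le d/3$, so $K$ is never doubled again. Hence $K<8\sqrt\kappa$ always, and blocks of this final length need $O(\sqrt\kappa\log(1/\varepsilon))$ steps in total.

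If $K^2<16\kappa$, take $t=K^2/(16\kappa)$. The block decreases $F$ by at least $K^2\Gamma/(32\kappa)$. Until the target is reached, the decreases at length $K$ therefore lie between $\varepsilon\Delta_0K^2/(32\kappa)$ and $\Delta_0$. They at least halve from block to block, except possibly at the last block. The steps spent on all such lengths number at most
$$\sum_{K=2^j<4\sqrt\kappa}K\Big(2+\log_2\frac{32\kappa}{\varepsilon K^2}\Big)=O\big(\sqrt\kappa\log(1/\varepsilon)\big).$$

Alternate the iterations of this method with those of Section 4, and report the better point. ∎

## 6. Proof of Theorem 2

We combine a multiscale resisting oracle in the style of Nemirovski and Yudin [8] with local smoothing as in Guzmán and Nemirovski [18]. Take $x_0=0$ and put
$$m=\min\{k+1,n\},\quad J=\lfloor k/n\rfloor+1,\quad\eta=\frac1{16m},\quad\omega=64^{-(J-1)},\quad\mu=\frac{\omega\eta}4.$$
Treat the output as a further query, and repeat it until there are exactly $Jm\ge k+1$ queries. All functions below depend only on the first $m$ coordinates, and $\|\cdot\|_\infty$ refers to those coordinates. We rescale at the end, by factors fixed in advance.

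**Construction.** There are $J$ stages $s=0,\dots,J-1$, each with $m$ queries. Start with $c_0=0$ and $h_0=0$, and write $\xi_s(v)=8^s(v-c_s)$. At the start of stage $s$, introduce the piece
$$v\mapsto h_s+64^{-s}\big(\|\xi_s(v)\|_\infty-2\big).$$
At the $i$th query $x$ of the stage, choose $j\le m$ maximizing $|\xi_s(x)_j|$ among the coordinates not yet chosen in this stage. Choose $\sigma_j\in\{\pm1\}$ with $\sigma_j\xi_s(x)_j\ge0$, and introduce the piece
$$v\mapsto h_s+64^{-s}\big(\sigma_j\xi_s(v)_j-i\eta\big).$$
At the end of the stage, with $\sigma$ its vector of signs, set
$$c_{s+1}=c_s-8^{-s}\sigma,\qquad h_{s+1}=h_s-\tfrac12\,64^{-s}.$$

Every piece is convex and 1-Lipschitz. For a convex 1-Lipschitz function $\varphi$, consider the Moreau envelope
$$\varphi_\mu(x)=\min_v\Big\{\varphi(v)+\frac{\|v-x\|^2}{2\mu}\Big\}.$$
It is convex, has $1/\mu$-Lipschitz gradient, has the same minimizers as $\varphi$, and satisfies $\varphi-\mu/2\le\varphi_\mu\le\varphi$. The minimizing $v$ lies within distance $\mu$ of $x$.

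Answer each query using the envelope of the maximum of the pieces introduced so far. From now on, $\varphi$ denotes the maximum of all the pieces.

**Consistency.** Let $x$ be a query in stage $s$. We claim that at $x$ every later piece lies at least $64^{-s}\eta$ below the current maximum. For later pieces of the same stage, this follows from the choice of $j$.

For later stages, put $U_s=h_s+64^{-s}\|\xi_s\|_\infty$. This function dominates every piece of stage $s$. Since $\xi_{s+1}=8(\xi_s+\sigma)$,
$$U_{s+1}\le h_s+64^{-s}\,\frac{\|\xi_s\|_\infty-3}{8}\le U_s.$$
Let $\nu=\|\xi_s(x)\|_\infty$. All pieces of later stages are thus at most $h_s+64^{-s}(\nu-3)/8$ at $x$. The current maximum there is at least $h_s+64^{-s}\max\{-\frac1{16},\nu-2\}$. Checking $\nu\le2$ and $\nu\ge2$ separately gives
$$\frac{\nu-3}8\le\max\Big\{-\frac1{16},\,\nu-2\Big\}-\frac1{16},$$
which proves the claim.

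It follows that $\varphi$ agrees with the current maximum on the ball of radius $\omega\eta/2=2\mu$ about $x$. Their envelopes agree on the ball of radius $\mu$. So all answers are those of $\varphi_\mu$.

**The gap.** For each stage $s$, with its sign vector $\sigma$, we have $\|\xi_s(c_J)+\sigma\|_\infty\le1/7$. Hence every piece of that stage is at most $h_s-\frac67 64^{-s}$ at $c_J$. Also $h_J\ge h_s-\frac{32}{63}64^{-s}$. Therefore $\min\varphi\le\varphi(c_J)\le h_J<0$.

The output $\hat x$ is the last query, so $\varphi(\hat x)\ge h_{J-1}-\omega/16=h_J+7\omega/16$. Thus
$$\varphi_\mu(\hat x)-\min\varphi_\mu\ge\frac{7\omega}{16}-\frac\mu2\ge\frac\omega4.$$
Since $\varphi(v)\ge\|v\|_\infty-2$, there is a minimizer of Euclidean norm at most $2\sqrt m$.

**Scaling.** Let $\alpha=R/(2\sqrt m)$. Apply the construction to the queries divided by $\alpha$, and take $f(x)=L\mu\alpha^2\varphi_\mu(x/\alpha)$. This function has $L$-Lipschitz gradient and a minimizer of norm at most $R$. The error of the output is at least
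$$\frac{L\mu\alpha^2\omega}{4}=\frac{LR^2\omega^2}{1024\,m^2}=\frac{LR^2}{1024\,m^2}\,4096^{-\lfloor k/n\rfloor}.\qquad\blacksquare$$
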